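\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Str}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vt}{\vartheta}

\begin{document}
\title[Strichartz estimates on singular cones]{Strichartz estimates on cones with singular cross sections and on polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\LL\geq0$ be an electromagnetic Schr\"odinger operator, homogeneous of degree $-2$, on a metric cone $C(Y)$ of dimension $n\geq2$. We determine the admissible pairs for which the global Strichartz estimates hold for the associated wave and Schr\"odinger equations, including $q=2$. The cross section $Y$ may be any closed manifold, the magnetic potential need only be bounded, the electric potential may have the critical integrability $L^{(n-1)/2}(Y)$ when $n\geq4$, and the Hardy constant may be critical. More generally, $Y$ may have faces, edges and corners of any depth that are modeled on spherical suspensions. The range is then governed by the lowest eigenvalues of $Y$ and of its iterated links. The proof rests on a transference principle which makes the estimates local in the cross section. As applications, we obtain Strichartz estimates without loss for the wave equation in polyhedra of every dimension, and for many-body Hamiltonians with inverse-square interactions.
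\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

\subsection{Background: cones and Strichartz estimates}
Let $(Y,h)$ be a connected Riemannian manifold of dimension $n-1$, not necessarily complete, and give $X=C(Y)=(0,\infty)\times Y$ the metric $dr^2+r^2h$. For a real one-form $A$ and a real function $V_0$ on $Y$, consider the forms
\[
Q_Y(f)=\int_Y|df+iAf|^2+V_0|f|^2,\qquad
Q_X(f)=\int_0^\infty\Big(\|\partial_rf\|_{L^2(Y)}^2+\frac{Q_Y(f)}{r^2}\Big)r^{n-1}dr
\]
on compactly supported Lipschitz functions. Let $L_Y$ and $\LL$ be their Friedrichs operators. When $A=0$ we have $\LL=\Delta_X+V_0r^{-2}$; all our Laplacians are nonnegative. By Hardy's inequality in $r$, the form $Q_X$ is nonnegative exactly when the following number is real:
\[
\nu_0(Y)=\big(\inf\operatorname{spec}L_Y+(\dim Y-1)^2/4\big)^{1/2}.
\]

We study the Cauchy problem
\begin{equation}\label{wave}
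\partial_t^2u+\LL u=F,\qquad u(0)=u_0,\quad\partial_tu(0)=u_1,
\end{equation}
and, with $\dot H^s=\LL^{-s/2}L^2(X)$, the Strichartz estimate
\begin{equation}\label{stri}
\|u\|_{L^q(\R;L^p(X))}+\|u\|_{L^\infty(\R;\dot H^s)}\lesssim\|u_0\|_{\dot H^s}+\|u_1\|_{\dot H^{s-1}}+\|F\|_{L^{\tilde q'}(\R;L^{\tilde p'}(X))}.
\end{equation}
To treat the wave equation ($\gamma=1$) together with the Schr\"odinger equation ($\gamma=2$), we call $(q,p)\in[2,\infty]\times[2,\infty)$ \emph{$\gamma$-admissible in dimension $n$} if
\begin{equation}\label{adm}
\frac2q\leq(n+\gamma-2)\Big(\frac12-\frac1p\Big),\qquad\text{and we put}\quad s_\gamma(q,p)=n\Big(\frac12-\frac1p\Big)-\frac\gamma q .
\end{equation}

The functional calculus on cones goes back to Cheeger and Taylor \cite{CT}. Strichartz estimates for inverse-square potentials in $\R^n$ are due to Burq, Planchon, Stalker and Tahvildar-Zadeh \cite{BPST1,BPST2}, and Mizutani \cite{Miz} studied the Schr\"odinger endpoint for the critical constant. In dimension two, flat cones and polygons were treated in \cite{Ford,BFHM,BFM}, and magnetic potentials in \cite{FZZ}. Zhang and Zheng \cite{ZZ2} proved \eqref{stri} when $n\geq3$, $Y$ is closed, $A=0$, $V_0$ is smooth and $\nu_0(Y)>0$, in the sharp range
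\begin{equation}\label{tip}
\frac1p>\frac12-\frac{1+\nu_0(Y)}{n};
\end{equation}
see \cite{ZZ1} for the Schr\"odinger equation. Jia and Zhang \cite{JZ2,JZ3} then included smooth magnetic potentials. Their wave estimates \cite{JZ3} hold in the range \eqref{tip} when $n\geq3$, $\nu_0(Y)>0$, and the geodesic flow of $Y$ satisfies a non-focusing condition. Focusing does destroy the dispersive estimate \cite{Taira,JZ4}. The results for general cross sections rely on a parametrix along entire geodesics of the cone, and so on the smoothness of $Y$.

\subsection{Main result and outline of the proof}
We remove the non-focusing condition, lower the regularity of the potentials, and allow $Y$ itself to be singular.

\begin{definition}
A \emph{section} of dimension $d\geq1$ is a connected Riemannian manifold $(Y,h)$ whose metric completion $\overline Y$ is compact, with potentials $A\in L^\infty_{\rm loc}(Y)$ and $V_0\in L^\ell_{\rm loc}(Y)$ such that $Q_Y$ is bounded below. Here
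\begin{equation}\label{ell}
\ell=d/2\ \text{ if }d\geq3,\qquad\ell>1\ \text{ if }d=2,\qquad\ell=1\ \text{ if }d=1 .
\end{equation}
A section of dimension $0$ is a point with a real number $V_0=L_Y$. The \emph{suspension} $\Sigma Z$ of a section $Z$ is $(0,\pi)_\theta\times Z$ with the metric $d\theta^2+\sin^2\theta\,h_Z$ and the potentials $A_Z$ and $V_{0,Z}/\sin^2\theta$.
\end{definition}

Polar coordinates identify $C(\Sigma Z)$ with $\R\times C(Z)$, potentials included.

\begin{definition}
Every section of dimension $0$ is \emph{stratified}. A section $Y$ of dimension $d\geq1$ is stratified if each $w\in\overline Y\setminus Y$ has a \emph{link}. This is a stratified section $Z$ of dimension $d-1$ such that a small ball about $w$ is isometric to a cap $\{\theta<\epsilon\}\subset\Sigma Z$, with $\theta=\dist(w,\cdot)$. On this ball the magnetic potentials must agree up to a gauge transformation, and the electric potentials up to a bounded function. The \emph{iterated links} of $Y$ are its links, their links, and so on.
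\end{definition}

Every closed manifold is stratified and has no links. Concentrating test functions at $w$ shows that $Q_{C(Z)}\geq0$, so $\nu_0(Z)$ is real for every iterated link $Z$.

\begin{theorem}\label{main}
Let $n\geq2$ and let $Y$ be a stratified section of dimension $n-1$ with $\LL\geq0$. Let $\gamma\in\{1,2\}$, let $(q,p)$ be $\gamma$-admissible, and put $s=s_\gamma(q,p)$.

{\rm(i)} The estimate
\begin{equation}\label{hom}
\|e^{it\LL^{\gamma/2}}f\|_{L^q(\R;L^p(X))}\lesssim\|f\|_{\dot H^s}
\end{equation}
holds if and only if
\begin{equation}\label{cond}
\frac1p>\frac12-\frac{1+\nu_0(Z)}{1+\dim Z}\qquad\text{for $Z=Y$ and for every iterated link $Z$ of $Y$.}
\end{equation}

{\rm(ii)} If $\gamma=1$, $(\tilde q,\tilde p)$ is $1$-admissible with $s_1(\tilde q,\tilde p)=1-s$, and $p,\tilde p$ both satisfy \eqref{cond}, then the solution of \eqref{wave} satisfies \eqref{stri}.
\end{theorem}

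\begin{corollary}\label{closed}
Let $Y$ be any closed connected manifold of dimension $n-1\geq1$. Let $A\in L^\infty(Y)$, let $V_0\in L^\ell(Y)$ with $\ell$ as in \eqref{ell}, and suppose that $\LL\geq0$. Then \eqref{hom} holds for an admissible pair if and only if \eqref{tip} holds.
\end{corollary}

\begin{remark}
Corollary \ref{closed}, with part {\rm(ii)} of the theorem, contains the wave Strichartz estimates of \cite{ZZ2,JZ3}, and our proof uses neither. It allows $n=2$ and $\nu_0=0$. For $n\geq4$, the space $L^{(n-1)/2}$ is the largest Lebesgue space in which all potentials give a semibounded form $Q_Y$.
\end{remark}

\begin{remark}
The conditions coming from the links do not follow from \eqref{tip}. Take the potential $a|x''|^{-2}$ on $\R^k_{x'}\times\R^m_{x''}$, with $k\geq1$, $m\geq3$, $a<0$ and $\nu=\sqrt{(m-2)^2/4+a}$ real. Then \eqref{tip} reads $1/p>(m/2-1-\nu)/(m+k)$, whereas \eqref{cond} reads $1/p>(m/2-1-\nu)/m$. If $V_0\geq0$, then \eqref{cond} holds for all $p<\infty$.
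\end{remark}

\begin{remark}
We do not treat singular points near which the metric is not exactly that of a suspension. Some restriction is to be expected, since a strictly convex boundary causes a loss of derivatives \cite{Iv}. Nor do we treat the double endpoint inhomogeneous Schr\"odinger estimate.
\end{remark}

The proof has three parts. The first is a transference principle, Proposition \ref{transfer}. Let $P$ and $P'$ be the square roots of the angular operators of two cones, restricted to one dyadic range of frequencies. If an operator $T$ and the commutator $P'T-TP$ are bounded on $L^2$, then $T$ turns a solution on the first cone into an absolutely convergent superposition of radial Riesz projections of solutions on the second. No Duhamel integral in time appears, so the endpoint $q=2$ needs no extra argument.

The second part takes $T$ to be a cutoff in $Y$. This makes the estimates a local property of the cross section. Near a regular point we replace $Y$ by a torus with large injectivity radius, where there is no focusing. Near a singular point we replace $C(Y)$ by $\R\times C(Z)$, which starts an induction on the dimension. The third part treats potentials in $L^{d/2}$ on the torus.

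Several ingredients are borrowed. Products of two Hankel transforms were used as Mellin multipliers to transfer estimates in \cite{PST}, and more recently for two-dimensional electromagnetic operators in \cite{FSWZZ,DGZ}. There each angular mode is matched with a single model mode, whereas our $T$ mixes the modes. Reaching an endpoint by superposing truncated free solutions is in the spirit of Ionescu and Kenig \cite{IK}. Section \ref{sec:torus} is a dyadic version of the dispersive estimate of Jia and Zhang \cite{JZ1} for large conjugate radius. The passage from Schr\"odinger decay to wave decay follows \cite{DPR}. The dyadic decomposition and the spectral cluster bound in Section \ref{sec:rough} follow ideas of \cite{DKS,BHSS}.

\subsection{Applications: polyhedra and many-body potentials}
A \emph{polyhedral domain} in $\R^n$ is a connected open set which is the interior of a finite union of $n$-dimensional closed convex polyhedra. It need not be convex or Lipschitz.

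\begin{theorem}\label{poly}
Let $\Omega\subset\R^n$, $n\geq2$, be a polyhedral domain and let $\Delta$ be its Dirichlet or Neumann Laplacian. Let $(q,p)$ be $\gamma$-admissible and $s=s_\gamma(q,p)$.

{\rm(i)} If $\Omega$ is a cone, then \eqref{hom} holds for $\LL=\Delta$, and \eqref{stri} holds for all $1$-admissible pairs with $s_1(q,p)+s_1(\tilde q,\tilde p)=1$.

{\rm(ii)} If $\Omega$ is bounded, then
\[
\|e^{it\Delta^{\gamma/2}}f\|_{L^q([0,1];L^p(\Omega))}\lesssim\big\|(1+\Delta)^{\frac12(s+\frac{\gamma-1}q)}f\big\|_{L^2(\Omega)}.
\]
In particular, the wave estimates hold without loss of derivatives.
\end{theorem}

For polygons, see \cite{BFM,BFHM}. We know of no earlier proof for general polyhedra in dimension $n\geq3$.

\begin{theorem}\label{many}
Let $\Xi_1,\dots,\Xi_J$ be proper linear subspaces of $\R^n$, $n\geq2$, and let $a_j\in\R$. Suppose that $\Delta+\sum_ja_j\dist(x,\Xi_j)^{-2}$ is nonnegative on $C_c^\infty(\R^n\setminus\bigcup\Xi_j)$, and let $\LL$ be its Friedrichs extension. Then Theorem \ref{main} applies to each component of $\R^n\setminus\bigcup\Xi_j$. In particular,
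\[
\|e^{it\LL}f\|_{L^q(\R;L^p(\R^n))}\lesssim\|f\|_{L^2},\qquad\frac2q+\frac np=\frac n2,\quad q>2 .
\]
This also holds for $q=2$, $n\geq3$, if and only if $\nu_0>0$ on every component. If all $a_j\geq0$, then \eqref{hom} holds for all admissible pairs and $\gamma=1,2$.
\end{theorem}

This covers the interactions $\sum_{i<j}a_{ij}|x_i-x_j|^{-2}$ of any number of particles, with no smallness condition. See \cite{Hong} for small interactions, and \cite{WXZZ} and its references for a single subspace.

Throughout, $\vt=\frac12-\frac1p$ and $N$ is a dyadic number, taken large unless stated otherwise. Implicit constants never depend on $N$. We fix an even $\eta\in C_c^\infty((-1,1))$ equal to $1$ on $[-\frac12,\frac12]$, and $\beta\in C_c^\infty((\frac18,8))$ with values in $[0,1]$, equal to $1$ on $[\frac14,4]$.

Section 2 collects the analytic tools, and Section 3 proves the transference principle. Section 4 treats the model operators. Theorem \ref{main} is proved in Section 5 and the applications in Section 6.

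\section{Some analytic tools}

\subsection{Forms and finite propagation speed}
By a \emph{space} of dimension $m$ we mean a connected Riemannian manifold $M$ with potentials $A\in L^\infty_{\rm loc}$ and $V$ such that:
\begin{itemize}
\item on each compact set, $|V|$ has form bound zero relative to the Laplacian;
\item the form $Q(f)=\int|df+iAf|^2+V|f|^2$ satisfies $Q\geq-c$ for some $c\geq0$;
\item $\operatorname{vol}B(z,\rho)\sim\rho^m$ for $0<\rho<\operatorname{diam}M$.
\end{itemize}
Balls may be centered in the completion. Stratified sections are spaces, and so are their cones and suspensions when $\nu_0$ is real. Indeed, the first property follows from Sobolev's inequality and Fubini's theorem. The last follows by induction, since the distance on $C(Z)$ is comparable to $|r-r'|+\min(r,r')\dist(z,z')$. Each space below is either bounded or a cone with $Q\geq0$.

We write $L$ for the Friedrichs operator and $\|f\|_{(N)}^2=Q(f)+N^2\|f\|_2^2$. Two balls are \emph{isomorphic} if they are isometric with the same potentials, up to gauge.

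\begin{lemma}\label{forms}
{\rm(i)} If $\chi$ is real, bounded and Lipschitz, then
\[
\|\chi f\|_{(N)}\lesssim\|f\|_{(N)},\qquad|Q(\chi f,g)-Q(f,\chi g)|\lesssim N^{-1}\|f\|_{(N)}\|g\|_{(N)}.
\]
If $\chi$ has compact support in $M$, then also $\|\chi f\|_{H^1}\lesssim\|f\|_{(N)}$.

{\rm(ii)} The operator $\cos(\tau\sqrt{L+c})$ has propagation speed at most one. Suppose that $B=B(w,\epsilon)$ and that $2B$ is isomorphic to a ball in a space $M'$, whose form is also $\geq-c$. If $F$ is an even Schwartz function with $\operatorname{supp}\hat F\subset[-\epsilon/2,\epsilon/2]$, then
\begin{equation}\label{local}
\one_BF(\sqrt{L+c})=\one_BF(\sqrt{L'+c})\one_{2B}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume $|\chi|\leq\frac12$. With $\chi_1=(1-\chi^2)^{1/2}$,
\[
Q(\chi f)+Q(\chi_1f)=Q(f)+\int(|d\chi|^2+|d\chi_1|^2)|f|^2 .
\]
This gives the first bound, and the $H^1$ bound follows from the assumptions on $A$ and $V$. (The latter bound also shows that $Q$ is closable.) For real $s$,
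\[
-c\|f\|_2^2\leq Q(e^{is\chi}f)=Q(f)+is\big(Q(\chi f,f)-Q(f,\chi f)\big)+s^2\|f\,d\chi\|_2^2 .
\]
Taking $s=\pm N$ and polarizing proves the second bound.

The identity $\operatorname{Re}Q(f,e^{2\chi}f)=Q(e^\chi f)-\|e^\chi f\,d\chi\|_2^2$ gives in the usual way the Davies--Gaffney estimate
\begin{equation}\label{DG}
\|\one_{U}e^{-t(L+c)}\one_{U'}\|_{2\to2}\leq e^{-\dist(U,U')^2/4t}.
\end{equation}
This is equivalent to propagation at speed at most one \cite[Theorem 3.4]{CS}. A finite energy wave supported in $\frac32B$ solves the equations for both $L$ and $L'$. So the two cosine propagators agree on $L^2(B)$ for $|\tau|\leq\epsilon/2$. Fourier inversion and taking adjoints give \eqref{local}.
\end{proof}

\subsection{Bernstein and Littlewood--Paley inequalities}
We say that $M$ satisfies $(B_p)$, where $2\leq p<\infty$, if
\[
\|\one_{(-\infty,N^2]}(L)\|_{2\to p}\lesssim N^{m\vt},\qquad N\geq1 .
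\]
On a cone this extends to all $N>0$ by scaling. By dyadic summation, $(B_p)$ is equivalent to $\|e^{-tL}\|_{2\to p}\lesssim t^{-m\vt/2}$ for $0<t\leq1$. It is also equivalent to
\begin{equation}\label{sob}
\|f\|_p\lesssim N^{m\vt}\big(\|f\|_2+\|(L/N^2)^mf\|_2\big).
\end{equation}
Fix $\varphi\in C_c^\infty((\frac14,4))$ with $\sum_{N\in2^\Z}\varphi(\lambda/N^2)=1$ for $\lambda>0$.

\begin{lemma}\label{LP}
Suppose that $M$ satisfies $(B_{p_2})$ with $p_2>2$.

{\rm(i)} Let $2\leq p<p_2$. For $\Phi\in C_c^\infty((0,\infty))$, the operators $\Phi(L/N^2)$ are uniformly bounded on $L^p$, and
\begin{equation}\label{square}
\|f\|_p\lesssim\|f_{\rm low}\|_p+\Big(\sum_N\|\varphi(L/N^2)f\|_p^2\Big)^{1/2},\qquad f_{\rm low}=f-\sum_N\varphi(L/N^2)f .
\end{equation}
The sums run over $N\geq N_0$ if $M$ is bounded, and over $N\in2^\Z$ if $M$ is a cone.

{\rm(ii)} Adding a bounded function to $V$ preserves $(B_{p_2})$.

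{\rm(iii)} If $M$ is bounded, then $L$ has discrete spectrum.
\end{lemma}

\begin{proof}
(i) Let $\tilde L=L$ on a cone and $\tilde L=L+c+1$ on a bounded space. Take $p<p_1<p_2$. Interpolating \eqref{DG} with the $L^{p_2'}\to L^{p_2}$ bound for the semigroup gives, for all $t>0$,
\[
\|\one_{B(z,\sqrt t)}e^{-t\tilde L}\one_{B(z',\sqrt t)}\|_{p_1'\to p_1}\lesssim\operatorname{vol}B(z,\sqrt t)^{2/p_1-1}e^{-c_1\dist(z,z')^2/t}.
\]
Under this bound and volume doubling, Blunck's theorem (\cite[Theorem 1.1]{Bl}; see also \cite{KU}) says that $F(\tilde L)$ is bounded on $L^p$ and $L^{p'}$ whenever $|\lambda^jF^{(j)}(\lambda)|\lesssim1$ for $j\leq m+2$. Khintchine's inequality, duality and Minkowski's inequality give \eqref{square}.

(ii) Write $e^{-\lambda^2}=\sum_{j\geq0}F_j(\lambda)$, where $F_j$ is even, $\hat F_j$ is supported in $[-2^j,2^j]$, and the Schwartz seminorms of $F_j$ decay faster than any power of $2^{j}$. The operator $F_j(\sqrt{t(L+c)})$ moves supports by at most $2^j\sqrt t$. By H\"older's inequality on balls of that radius, its norm on $L^{p_2}$ is at most $C(2^j\sqrt t)^{m(1/2-1/p_2)}$ times its $L^2\to L^{p_2}$ norm. Hence $e^{-tL}$ is uniformly bounded on $L^{p_2}$ for $t\leq1$.

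Now expand the perturbed semigroup in its Dyson series. In the $j$-th term, one of the $j+1$ time intervals has length at least $t/(j+1)$. We use the $L^2\to L^{p_2}$ bound on that interval, the $L^2$ bound before it and the $L^{p_2}$ bound after it. The resulting series converges.

(iii) The unit ball in the range of $\one_{(-\infty,N^2]}(L)$ is bounded in $L^{p_2}$ and in $H^1_{\rm loc}$. As $M$ has finite volume, it is precompact in $L^2$.
\end{proof}

\begin{lemma}\label{Bern}
{\rm(i)} A closed manifold with $A\in L^\infty$ and $V\in L^\ell$, $\ell$ as in \eqref{ell}, satisfies $(B_p)$ for all $p<\infty$.

{\rm(ii)} Suppose that $M$ is covered by finitely many balls whose doubles are isomorphic to balls in spaces satisfying $(B_p)$. Then $M$ satisfies $(B_p)$.
\end{lemma}

\begin{proof}
(i) This is Nash's argument. By the diamagnetic inequality and truncation, it suffices to take $A=0$, $V$ bounded and $f\geq0$, provided the constants depend only on the form bounds of $V$. Let $p>2$ and $u=e^{-tL}f$. Then
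\[
\tfrac d{dt}\|u\|_p^p\leq-\|u^{p/2}\|_{H^1}^2+C\|u\|_p^p,\qquad\|u^{p/2}\|_{H^1}^2\gtrsim\|u\|_p^p\big(\|u\|_p/\|u\|_2\big)^{2/(m\vt)},
\]
the second bound being a Gagliardo--Nirenberg inequality. Integration gives $\|u\|_p\lesssim t^{-m\vt/2}\|f\|_2$ for $t\leq1$.

(ii) Apply \eqref{local} to $F(\cdot/N)$, where $F\geq1$ on $[-2,2]$ and $\hat F$ has small support.
\end{proof}

\begin{lemma}\label{link}
Let $Z$ be a bounded space of dimension $m-1\geq1$ with $\nu_0(Z)$ real. Suppose that a ball in $M$ is isomorphic to a ball about the tip of $C(Z)$ or about a pole of $\Sigma Z$. If $M$ satisfies $(B_p)$ with $p>2$, then so does $Z$, and $m\vt<1+\nu_0(Z)$.
\end{lemma}

\begin{proof}
On the ball $\{\theta<\epsilon\}$ we have
\[
L=-\partial_\theta^2-(m-1)\frac{\varpi'}{\varpi}\partial_\theta+\frac{L_Z}{\varpi^2},\qquad\varpi=\theta\ \text{ or }\ \varpi=\sin\theta .
\]
Apply \eqref{sob} to $\eta(N(\theta-\epsilon/2))g$, where $g=\one_{(-\infty,N^2]}(L_Z)g$. We get $N^{-1/p}\|g\|_p\lesssim N^{m\vt-1/2}\|g\|_2$, which is $(B_p)$ for $Z$.

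By Lemma \ref{LP}(iii), $L_Z$ has a ground state $e_0$. Put $a=\nu_0(Z)+1-m/2$. The function $\varpi^ae_0$ solves $Lf=c_0f$ on the ball, with $c_0=0$ or $c_0=a(a+m-1)$. Thus, for real compactly supported $\psi$,
\[
Q(\psi(\theta)\varpi^ae_0)=\|e_0\|_2^2\int(\psi'^2+c_0\psi^2)\varpi^{2\nu_0(Z)+1}d\theta .
\]
Logarithmic cutoffs at $\theta=0$ show that $\psi\varpi^ae_0$ is in the form domain whenever $\psi$ is smooth, constant near $0$ and zero near $\epsilon$. The operator $L$ preserves this class of functions. By \eqref{sob} they belong to $L^p$, so $ap+m>0$. This is the claimed inequality.
\end{proof}

\subsection{Separation of variables}
Let $Y$ be a point or a bounded space with discrete spectrum, and assume that $\nu_0(Y)$ is real. Put $d=\dim Y$ and $m=d+1$. For the induction we work with $\LL_k=\Delta_{\R^k}+\LL$ on $\R^k\times C(Y)$, $k\geq0$. Fix $\gamma$ and a $\gamma$-admissible pair $(q,p)$ in dimension $D=k+m$. Write $\XX=L^q(\R;L^p(\R^k\times C(Y)))$.

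Let $\mathcal O=\{(\xi,\rho)\in\R^k\times(0,\infty):\frac12<|(\xi,\rho)|<2\}$. Given a finite-dimensional Hilbert space $E$, a self-adjoint operator $P\geq0$ on $E$, and $b\in C_c^\infty(\mathcal O;E)$, define
\[
U_Pb(t,x,r)=r^{1-\frac m2}\int_{\mathcal O}e^{ix\cdot\xi+it|(\xi,\rho)|^\gamma}J_P(r\rho)b(\xi,\rho)\,\rho\,d\rho\,d\xi,\qquad\|b\|^2=\int_{\mathcal O}\|b\|_E^2\,\rho\,d\rho\,d\xi .
\]
When $E\subset L^2(Y)\cap L^p(Y)$, let $\Str(E,P)$ be the best constant in $\|U_Pb\|_\XX\leq\Str(E,P)\|b\|$.

Put $P_Y=(L_Y+(m-2)^2/4)^{1/2}$. On the eigenspace $P_Y=\nu$, the operator $\LL$ is diagonalized by the Hankel transform of order $\nu$ \cite{CT}. Hence the estimate
\begin{equation}\label{unit}
\|e^{it\LL_k^{\gamma/2}}f\|_\XX\lesssim\|f\|_2\qquad\text{for }f=\one_{[1/4,4]}(\LL_k)f
\end{equation}
is equivalent to a uniform bound for $\Str(E,P_Y)$ over the finite-dimensional spectral subspaces $E$ of $L_Y$.

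Such an $f$ equals $\int\psi(t)e^{it\LL_k^{\gamma/2}}f\,dt$ for a fixed Schwartz function $\psi$. So \eqref{unit} gives $\|f\|_p\lesssim\|f\|_2$. By scaling and summation,
\begin{equation}\label{StoB}
\eqref{unit}\ \text{ implies }(B_p)\text{ on the cone }\R^k\times C(Y).
\end{equation}

\section{A transference principle}

\subsection{Changing the angular operator}
Let $\sigma=m\vt$.

\begin{proposition}\label{transfer}
Let $P,P'\geq0$ be self-adjoint operators on finite-dimensional Hilbert spaces $E$ and $E'\subset L^2(Y)\cap L^p(Y)$. Suppose that, for some $N,K\geq1$, the spectra of $P+1-\sigma$ and $P'+1-\sigma$ lie in $[N/K,KN]$. Then every linear map $T:E\to E'$ satisfies
\[
\|TU_Pb\|_\XX\leq C_{K,m,p}\big(\|T\|+\|P'T-TP\|\big)\Str(E',P')\|b\|.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the Mellin transform.} For $\frac12<\operatorname{Re}\zeta<1+\nu$ we have \cite[\S13.24]{Wat}
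\[
\int_0^\infty z^{-\zeta}J_\nu(z)\,dz=S_\nu(\zeta):=2^{-\zeta}\frac{\Gamma(\frac{\nu+1-\zeta}2)}{\Gamma(\frac{\nu+1+\zeta}2)}.
\]
Fix $(t,x)$ and let $c_b(\rho)=\int e^{ix\cdot\xi+it|(\xi,\rho)|^\gamma}b\,d\xi$, a function in $C_c^\infty((0,\infty);E)$. The component of $U_Pb$ with $P=\nu$ is $O(r^{\nu+1-m/2})$ at $0$ and decays rapidly at infinity. Fubini's theorem and analytic continuation to $\zeta=\sigma+i\alpha$, $\alpha\in\R$, give
\begin{equation}\label{mellin}
\mathcal M(U_Pb)(\alpha):=\int_0^\infty r^{\frac mp-i\alpha}U_Pb\,\frac{dr}r=S_P(\zeta)\int_0^\infty\rho^\zeta c_b(\rho)\,d\rho .
\end{equation}
The last integral is a Schwartz function of $\alpha$.

The map $u\mapsto r^{m/p}u$ is an isometry from $L^p(r^{m-1}dr)$ to $L^p(dr/r)$, and $\mathcal M$ is this map followed by the Fourier transform in $\log r$. By the theorem of M.~Riesz, the operators $\Pi_\tau=\mathcal M^{-1}\one_{\alpha>\tau}\mathcal M$ are bounded on $L^p(r^{m-1}dr)$, uniformly in $\tau\in\R$. They act only in $r$, so they are uniformly bounded on $\XX$.

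\emph{Step 2: a multiplier of bounded variation.} Put
\[
W(\alpha)=S_{P'}(\zeta)^{-1}TS_P(\zeta),\qquad G=P'T-TP .
\]
We claim that
\begin{equation}\label{BV}
\|W(\alpha)\|\lesssim\|T\|,\qquad\|W'(\alpha)\|\lesssim\frac{N}{N^2+\alpha^2}\|G\|.
\end{equation}
We have $|S_\nu(\zeta)|=2^{-\sigma}|\Gamma(z)/\Gamma(z+\sigma)|$ with $z=(\nu+1-\sigma+i\alpha)/2$. By Stirling's formula this is comparable to $(N+|\alpha|)^{-\sigma}$ on both spectra. Hence $\|S_{P'}^{-1}\|\|S_P\|\lesssim1$, and the first bound follows.

Let $\Theta=P+1-\sigma$, $\Theta'=P'+1-\sigma$, $z_l^-=2l-i\alpha$ and $z_l^+=2l+2\sigma+i\alpha$. The partial fraction expansion of $\Gamma'/\Gamma$ gives
\[
S_P^{-1}\partial_\alpha S_P=\text{const}+i\sum_{l\geq0}\Big((\Theta+z_l^-)^{-1}+(\Theta+z_l^+)^{-1}-\frac1{l+1}\Big).
\]
Since $T(\Theta+z)^{-1}-(\Theta'+z)^{-1}T=(\Theta'+z)^{-1}G(\Theta+z)^{-1}$, we obtain
\[
W'(\alpha)=iS_{P'}^{-1}\Big(\sum_{l\geq0}\sum_\pm(\Theta'+z_l^\pm)^{-1}G(\Theta+z_l^\pm)^{-1}\Big)S_P .
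\]
For $\operatorname{Re}z\geq0$,
\[
(\Theta'+z)^{-1}G(\Theta+z)^{-1}=(N+z)^{-2}G+O\big(N(N+|z|)^{-3}\|G\|\big).
\]
The error terms sum to $O(N(N+|\alpha|)^{-2}\|G\|)$. For the main terms, comparison with an integral gives
\[
\sum_{l\geq0}(N+z_l^\pm)^{-2}=\frac1{2(N\pm i\alpha)}+O\big((N+|\alpha|)^{-2}\big).
\]
The two leading terms add up to $N/(N^2+\alpha^2)$. This proves \eqref{BV}.

\emph{Step 3: superposition.} By \eqref{BV}, $W(\alpha)=W(-\infty)+\int\one_{\alpha>\tau}W'(\tau)\,d\tau$. Insert this in $TS_P=S_{P'}W$ and use \eqref{mellin} for $P$ and for $P'$. We get
\[
TU_Pb=U_{P'}\big(W(-\infty)b\big)+\int_\R\Pi_\tau U_{P'}\big(W'(\tau)b\big)\,d\tau .
\]
Minkowski's inequality and \eqref{BV} finish the proof.
\end{proof}

In particular, taking $T=I$, a bounded change of $P$ changes $\Str(E,P)$ by at most a bounded factor.

\begin{corollary}\label{low}
If $E\subset L^2(Y)\cap L^p(Y)$ is finite-dimensional, $P\geq0$ and $P+1-\sigma>0$, then $\Str(E,P)<\infty$.
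\end{corollary}

\begin{proof}
We may assume that $\dim E=1$. Let $E'$ be spanned by a linear function on $\mathbb S^{m-1}$, and let $P'=m/2$. Then $U_{P'}b$ is a free solution in $\R^{k+m}$, so $\Str(E',P')<\infty$ by the Euclidean estimates \cite{KT}. Apply Proposition \ref{transfer} with $N=1$ and an isometry $T$.
\end{proof}

\subsection{Cutoffs in the cross section}
Let $E_N(L)$ and $\tilde E_N(L)$ be the spectral subspaces on which $L\in[N^2/4,4N^2]$ and $L\in[N^2/16,16N^2]$, respectively. Fix $\Phi\in C_c^\infty((\frac1{16},16))$ with values in $[0,1]$, equal to $1$ on $[\frac14,4]$. If $P,P'\geq N/4$, then $T=\int_0^\infty e^{-sP'}(P'T+TP)e^{-sP}ds$, and so
\begin{equation}\label{syl}
\|T\|\leq2N^{-1}\|P'T+TP\|.
\end{equation}

\begin{lemma}\label{cut}
Let $Y,Y'$ be bounded spaces that satisfy $(B_{p_2})$ and share an open subset as Riemannian manifolds. Let $\chi$ be a bounded real function supported there. Suppose that multiplication by $\chi$ maps each form domain into the other, and that
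\begin{equation}\label{defect}
|Q'(\chi g,g')-Q(g,\chi g')|\leq\varepsilon_N\|g\|_{(N)}\|g'\|_{(N)},\qquad\varepsilon_N\to0 .
\end{equation}
Define $T_N=\Phi(L'/N^2)\chi:E_N(L)\to\tilde E_N(L')$. Then, for $2\leq p<p_2$,
\[
\|T_Ng-\chi g\|_p\leq o(1)\|g\|_p\qquad(g\in E_N(L),\ N\to\infty).
\]
If $\varepsilon_N=O(1/N)$, then also $\|\sqrt{L'}\,T_N-T_N\sqrt L\|\lesssim1$.
\end{lemma}

\begin{proof}
Let $R=N^2(L+N^2)^{-1}$, and define $R'$ likewise. For $g=Rf$ and $g'=R'f'$,
\[
\langle(\chi R-R'\chi)f,f'\rangle=N^{-2}\big(Q'(\chi g,g')-Q(g,\chi g')\big).
\]
As $\|Rf\|_{(N)}\lesssim N\|f\|_2$, we get $\|\chi R-R'\chi\|\lesssim\varepsilon_N$. Therefore $\|\chi e^{isR}-e^{isR'}\chi\|\lesssim|s|\varepsilon_N$.

Now $\Phi(L/N^2)$ is a fixed $C_c^\infty$ function of $R$. By Fourier inversion, $\Phi(L'/N^2)\chi-\chi\Phi(L/N^2)$ is $O(\varepsilon_N)$ on $L^2$. By Lemma \ref{LP}(i) it is $O(1)$ on $L^{p_1}$ for $p<p_1<p_2$. So it is $o(1)$ on $L^p$, which is the first claim.

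For the second, \eqref{defect} applied to $g$ and $\Phi(L'/N^2)g'$ gives $\|L'T_N-T_NL\|\lesssim N$. Apply \eqref{syl} to the operator $\sqrt{L'}\,T_N-T_N\sqrt L$.
\end{proof}

\section{Strichartz estimates for the model operators}

In this section $Y$ is a closed manifold of dimension $d\geq1$, and $m=d+1$.

\subsection{A dispersive criterion}

\begin{lemma}\label{crit}
Let $P\geq0$ act on a finite-dimensional Hilbert space $E$, and let $T:E\to L^\infty(Y)$ be linear. Suppose that $\|T\|_{E\to L^2}\lesssim1$ and
\begin{equation}\label{disp}
\|Te^{-i\pi P/2}J_P(z)T^*\|_{L^1(Y)\to L^\infty(Y)}\lesssim\varepsilon z^{(d-1)/2},\qquad z>0 .
\end{equation}
Then $\|TU_Pb\|_\XX\lesssim\varepsilon^{\vt}\|b\|$.
\end{lemma}

\begin{proof}
Multiplying the measure on $Y$ by $\varepsilon$ and $T$ by $\varepsilon^{-1/2}$ reduces the proof to $\varepsilon=1$. Let $H$ be the operator on $E$-valued functions of $(x,r)$ that acts on $U_Pb$ by multiplying $b$ by $|(\xi,\rho)|^2$. By Weber's formula \cite[\S13.31]{Wat}, the kernel of $e^{-i\tau H}$, $\tau>0$, is the free Schr\"odinger kernel in $x$ times
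\[
(rr')^{1-\frac m2}\frac{e^{i(r^2+r'^2)/4\tau}}{2i\tau}\,e^{-i\pi P/2}J_P\Big(\frac{rr'}{2\tau}\Big).
\]
So \eqref{disp} gives $\|Te^{-zH}T^*\|_{1\to\infty}\lesssim|z|^{-D/2}$ for imaginary $z$. This extends to $\operatorname{Re}z>0$ by the Phragm\'en--Lindel\"of principle, applied to $z^{D/2}\langle e^{-zH}T^*f,T^*g\rangle$. Write
\[
\Phi(\lambda)^2e^{it\lambda^{\gamma/2}}=\int\psi_t(\tau)e^{-(1-i\tau)\lambda}d\tau .
\]
If $\gamma=2$, then $\psi_t$ is the translate by $t$ of a Schwartz function. If $\gamma=1$ and $|t|\geq1$, stationary phase shows that $|\psi_t(\tau)|\lesssim|t|^{-1/2}$ for $|\tau|\sim|t|$, and that $\psi_t$ decays rapidly in $|t|+|\tau|$ elsewhere. Hence
\[
\|T\Phi(H)^2e^{itH^{\gamma/2}}T^*\|_{1\to\infty}\lesssim(1+|t|)^{-\varsigma},\qquad\varsigma=(D+\gamma-2)/2 .
\]
The operators $T\Phi(H)e^{itH^{\gamma/2}}$ are also uniformly bounded on $L^2$. By Keel and Tao \cite[Theorem 1.2]{KT}, these two facts give the $L^2\to L^qL^p$ bound whenever $q\geq2$, $2\leq p<\infty$ and $1/q\leq\varsigma\vt$.
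\end{proof}

\subsection{Manifolds with large injectivity radius}\label{sec:torus}

\begin{lemma}\label{torus}
Every point of a Riemannian manifold has a neighborhood isometric to an open subset of a closed manifold with injectivity radius greater than $10$.
\end{lemma}

\begin{proof}
Write the metric as $h(x)$ in normal coordinates, and let $h_0$ be the Euclidean metric. Give the torus $\R^d/(100\Z)^d$ the metric $h_0+\eta(|x|/\epsilon)(h-h_0)$. Its Christoffel symbols are $O(\epsilon)$, and its curvature is $O(1)$ and supported in $|x|\leq\epsilon$.

A unit speed geodesic of length at most $30$ therefore has constant velocity up to $O(\epsilon)$. For small $\epsilon$ it is not a loop, and it spends time $O(\epsilon)$ in $|x|\leq\epsilon$. In a parallel frame, a Jacobi field with $J(0)=0$ satisfies $|J(s)-sJ'(0)|\lesssim\epsilon s|J'(0)|$. So there are no conjugate points. By Klingenberg's lemma the injectivity radius is at least $15$.
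\end{proof}

For the rest of this section the injectivity radius of $Y$ exceeds $10$, and $\Lambda=\sqrt{\Delta_Y}$. We use two standard facts. The first is the kernel bound given by the Hadamard parametrix (see \cite[Chapters 2--3]{So2}): for $|\omega|\leq2\pi$, and $\phi$ in a bounded subset of $C_c^\infty([\frac18,8])$,
\begin{equation}\label{had}
|\phi(\Lambda/N)e^{i\omega\Lambda}(y,y')|\lesssim N^d(1+N|\omega|)^{-\frac{d-1}2}\big(1+N\big||\omega|-\dist(y,y')\big|\big)^{-2}.
\end{equation}
The second is that $\|F(\Lambda)\|_{1\to\infty}\lesssim N^d\sup|F|$ when $\operatorname{supp}F\subset[0,8N]$.

We also note that $|J_\nu(z)|\leq(z/2)^\nu/\Gamma(\nu+1)\leq(ez/2\nu)^\nu$, whence
\begin{equation}\label{small}
|J_\nu(z)|\lesssim2^{-N/8}(z/N)^{(d-1)/2}\qquad\text{for }\nu\geq N/8,\ z\leq N/32 .
\end{equation}

The shifts $\mu$ in the next proposition will be needed for singular potentials.

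\begin{proposition}\label{free}
For $\mu\in\R$, let $E^\mu$ be the spectral subspace on which both $\Lambda$ and $\Lambda-\mu$ lie in $[N/4,4N]$. Then $\Str(E^\mu,\Lambda-\mu)\lesssim1$, uniformly in $N$ and $\mu$.
\end{proposition}

\begin{proof}
Let $T=\beta(\Lambda/N)\beta((\Lambda-\mu)/N)$, and let $P=\Lambda-\mu$ on the range of $T$. Since $T=I$ on $E^\mu$, it suffices to prove \eqref{disp} with $\varepsilon=1$. For $z\leq N/32$ this follows from \eqref{small}. So let $z>N/32$.

Schl\"afli's formula \cite[\S6.2]{Wat} can be written
\[
e^{-i\pi\nu/2}J_\nu(z)=\frac1{2\pi}\int e^{-i(z\cos\omega+\nu\omega)}d\omega .
\]
The contour is the broken line through $-\frac\pi2-i\infty$, $-\frac\pi2$, $\frac{3\pi}2$, $\frac{3\pi}2-i\infty$. Take $\psi\in C_c^\infty((-\frac\pi2,\frac{3\pi}2))$ equal to $1$ on $[-\frac\pi4,\frac{5\pi}4]$, extended by zero to the contour. On the support of $1-\psi$, the derivative of the phase is $\nu+z|\sin\omega|$ and the higher derivatives are $O(z|\sin\omega|)$. Integration by parts along the contour shows that this part is $O(N^{-d})$ for $\nu\sim N$. Its contribution to \eqref{disp} is $O(1)$.

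Let $\delta=N/(32z)$, and split $\psi$ by means of $\eta(\omega/\delta)$. For $|\omega|\leq\delta$ and $\nu\geq N/8$ we have $\nu-z\sin\omega\gtrsim N$. After rescaling, integration by parts bounds the inner part by $\delta(1+N\delta)^{-(d+1)/2}$. Its contribution to \eqref{disp} is therefore $O(N^{d-1}(N\delta)^{-(d-1)/2})$. By \eqref{had}, the kernel of the outer part is at most a constant times
\[
\int_{\delta/2\leq|\omega|\leq2\pi}|T^2e^{-i\omega\Lambda}(y,y')|\,d\omega\lesssim N^{d-1}(N\delta)^{-(d-1)/2}.
\]
Finally, $N^{d-1}(N\delta)^{-(d-1)/2}=(32z)^{(d-1)/2}$.
\end{proof}

\subsection{Critically singular potentials}\label{sec:rough}

\begin{proposition}\label{rough}
Let $d\geq2$, $\ell>1$ and $\frac d2\leq\ell<\frac{d+1}2$. Let $L=\Delta_Y+V$, with $V$ real. If $\|V\|_\ell$ is smaller than a constant depending only on $Y$ and $\ell$, then $\Str(\tilde E_N(L),\sqrt L)\lesssim1$.
\end{proposition}

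\begin{proof}
The case $p=2$ is trivial, so let $p>2$. As $\tilde E_N=E_{N/2}+E_{2N}$, it suffices to treat $E_N=E_N(L)$. By Proposition \ref{transfer} we may replace $\sqrt L$ by its integer part $P=\lfloor\sqrt L\rfloor$. We write $g_j$ for the component of $g\in E_N$ on which $P=j$, and $\Phi$ for $\Phi(\Delta_Y/N^2)$.

Since $V$ has form bound zero, Lemmas \ref{Bern}(i) and \ref{cut}, with $\chi=1$, give
\begin{equation}\label{absorb}
\|g\|_a\leq2\|\Phi g\|_a\qquad(g\in E_N)
\end{equation}
for each fixed $a\in[2,\infty)$ and large $N$.

\emph{Step 1: a representation formula.} For $v(\omega)=\eta(\omega)e^{-i\omega P}g$, two integrations by parts give
\[
\Phi g=\int_0^1\Phi\frac{\sin\omega\Lambda}\Lambda(v''+\Delta_Yv)\,d\omega .
\]
Here $v''+\Delta_Yv=G(\omega)e^{-i\omega P}g-Vv$, where $G=\eta''-2i\eta'P+\eta(L-P^2)$ and $\|G\|+\|G'\|\lesssim N$. Thus
\begin{equation}\label{rep}
\Phi g=T_0g-\sum_jR(j)Vg_j,\qquad R(j)=\int_0^1\eta(\omega)e^{-ij\omega}\Phi\frac{\sin\omega\Lambda}\Lambda\,d\omega ,
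\end{equation}
where $T_0=(T_+-T_-)/2i$ and $T_\pm=\int_0^1e^{\pm i\omega\Lambda}\Phi\Lambda^{-1}G(\omega)e^{-i\omega P}d\omega$. One more integration by parts gives $\|\pm\Lambda T_\pm-T_\pm P\|\lesssim1$. By \eqref{syl}, $\|T_-\|\lesssim N^{-1}$. Hence
\begin{equation}\label{T0}
\|T_0\|+\|\Lambda T_0-T_0P\|\lesssim1 .
\end{equation}

\emph{Step 2: dyadic pieces.} Write $R(j)=\sum_\delta R_\delta(j)$, over dyadic $\delta\in[1/N,1]$. The piece $R_\delta(j)$ is defined by replacing $\eta(\omega)$ with $\eta(\omega/\delta)-\eta(2\omega/\delta)$, or with $\eta(N\omega)$ when $\delta=1/N$. Let $\pi_i=\one_{[i,i+1)}(\Lambda)$. For integers $0\leq j\leq8N$ and $\mu$, integration by parts gives
\begin{equation}\label{mult}
\|\pi_{j+\mu}R_\delta(j)\|_{2\to2}\lesssim N^{-1}\delta(1+\delta|\mu|)^{-2}.
\end{equation}
By \eqref{had}, there is a function $\mathcal K_{y,y'}$, independent of $j$, such that
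\begin{equation}\label{ker}
R_\delta(j)(y,y')=\int_0^\delta e^{-ij\omega}\mathcal K_{y,y'}(\omega)\,d\omega,\qquad\|\mathcal K_{y,y'}\|_{L^1}\lesssim N^{d-2}(N\delta)^{-\frac{d-1}2}.
\end{equation}

Sogge's theorem \cite{So1} states that, for $i\lesssim N$,
\[
\|\pi_i\|_{2\to a}\lesssim N^{e(a)},\qquad e(a)=d\Big(\frac12-\frac1a\Big)-\frac12,\qquad a_0:=\frac{2(d+1)}{d-1}\leq a\leq\infty .
\]
With \eqref{mult} this gives $\|R_\delta(j)\|_{a_0'\to a_0}\lesssim N^{2e(a_0)-1}$. We interpolate with the $L^1\to L^\infty$ bound from \eqref{ker} and sum in $\delta$. The result is
\begin{equation}\label{res}
\|R(j)\|_{a'\to a}\lesssim N^{2e(a)-1}\qquad(a>a_0).
\end{equation}
By orthogonality in $j$, we also have for $a_0\leq a\leq\infty$
\begin{equation}\label{orth}
\Big\|\sum_j\pi_{j+\mu}R_\delta(j)F_j\Big\|_2\lesssim N^{e(a)-1}\delta(1+\delta|\mu|)^{-2}\Big(\sum_j\|F_j\|_{a'}^2\Big)^{1/2}.
\end{equation}

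\emph{Step 3: a space-time bound.} Let $\HH=\ell^2_j(L^2(\mathcal O))$, where $N/4\leq j\leq4N-1$. Put $\mathcal R_\delta F=\sum_jU_j(R_\delta(j)F_j)$, where $U_j$ is $U_P$ for the scalar $P=j$. We claim that for each $a>a_0$ there is $\epsilon>0$ such that
\begin{equation}\label{gain}
\|\mathcal R_\delta F\|_\XX\lesssim N^{e(a)-1}(N\delta)^{-\epsilon}\|F\|_{L^{a'}(Y;\HH)}.
\end{equation}
By interpolation, it suffices to prove this with $\epsilon=0$ for $a=a_0$, and with $\epsilon>0$ for $a=\infty$.

For $a=a_0$, write
\[
\mathcal R_\delta F=\sum_\mu U_{\lfloor\Lambda\rfloor-\mu}b^\mu,\qquad b^\mu=\sum_j\pi_{j+\mu}R_\delta(j)F_j .
\]
The function $b^\mu$ takes values in $E^\mu$. By Propositions \ref{free} and \ref{transfer}, the $\mu$-th term is $O(\|b^\mu\|)$ in $\XX$. Now use \eqref{orth} and Minkowski's inequality, noting that $a'\leq2$, and sum over $\mu$.

For $a=\infty$, it suffices to treat a point source at $y_0\in Y$. Let $E=\ell^2(\Z\cap[N/8,8N])$, let $P$ be multiplication by $j$, and let
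\[
Tc=N^{-\frac{d-3}2}\sum_j\beta(j/N)c_jR_\delta(j)(\cdot,y_0).
\]
By \eqref{orth} with $a=\infty$, $\|T\|_{E\to L^2}\lesssim1$. By \eqref{ker}, the left side of \eqref{disp} is at most a constant times
\[
\delta^{1-d}\sup_{|\omega|\leq\delta}|s(\omega)|,\qquad s(\omega)=\sum_j\beta(j/N)^2(-i)^jJ_j(z)e^{ij\omega}.
\]
We show that
\begin{equation}\label{JA}
|s(\omega)|\lesssim(z\delta/N)^{(d-1)/2}\qquad(|\omega|\leq\delta).
\end{equation}
For $z\leq N/32$ this follows from \eqref{small}. Otherwise we use the expansion $e^{-iz\cos\omega}=\sum_{j\in\Z}(-i)^jJ_j(z)e^{ij\omega}$. It shows that $s$ is the convolution of $e^{-iz\cos\omega}$ with an $L^1$-normalized Schwartz function at scale $1/N$. So $|s|\lesssim1$, which settles the case $z\delta\geq N$.

This Schwartz function has frequencies comparable to $N$, so we may move $d-1$ derivatives onto $e^{-iz\cos\omega}$, gaining $N^{-1}$ for each. Since $|\partial_\omega^{d-1}e^{-iz\cos\omega}|\lesssim(z|\omega|+z^{1/2})^{d-1}$ and $\delta\geq1/N$, we find for $z\delta\leq N$ that
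\[
|s(\omega)|\lesssim\big(z\delta/N+z^{1/2}/N\big)^{d-1}\lesssim(z\delta/N)^{(d-1)/2}.
\]
This proves \eqref{JA}. Thus \eqref{disp} holds with $\varepsilon=(N\delta)^{-(d-1)/2}$. As $e(\infty)-1=(d-3)/2$, Lemma \ref{crit} gives \eqref{gain} for $a=\infty$ with $\epsilon=(d-1)\vt/2$.

\emph{Step 4: conclusion.} Take $a=2\ell'$. Then $a_0<a<\infty$, $1/a'=1/\ell+1/a$, and $2e(a)-1=d/\ell-2\leq0$. Suppose first that $g=g_j$. By Sogge's theorem, the Cauchy--Schwarz inequality and \eqref{T0},
\[
\|T_0g\|_a\lesssim N^{e(a)}\big(\|T_0g\|_2+\|(\Lambda-j)T_0g\|_2\big)\lesssim N^{e(a)}\|g\|_2 .
\]
So \eqref{absorb}, \eqref{rep} and \eqref{res} give $\|g\|_a\leq CN^{e(a)}\|g\|_2+C\|V\|_\ell\|g\|_a$, with $C$ independent of $V$. For small $\|V\|_\ell$ we conclude that $\|g_j\|_a\lesssim N^{e(a)}\|g_j\|_2$.

Now let $b$ take values in $E_N$, and put $F_j=Vb_j$. The inequalities of H\"older and Minkowski give $\|F\|_{L^{a'}(Y;\HH)}\lesssim N^{e(a)}\|b\|$. By \eqref{absorb} with exponent $p$, and \eqref{rep},
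\[
\|U_Pb\|_\XX\leq2\|T_0U_Pb\|_\XX+2\sum_\delta\|\mathcal R_\delta F\|_\XX .
\]
The first term is $O(\|b\|)$ by \eqref{T0} and Propositions \ref{transfer} and \ref{free}. By \eqref{gain}, the second is $O(N^{2e(a)-1}\|b\|)=O(\|b\|)$.
\end{proof}

\section{Strichartz estimates on stratified cones}

\subsection{The induction on the dimension}

\begin{proposition}\label{ind}
Let $Y$ be a stratified section of dimension $d\geq0$ with $\nu_0(Y)$ real, and let $p_0\in[2,\infty)$ satisfy \eqref{cond}. Then there is $p_1>p_0$ such that \eqref{unit} holds for all $k\geq0$, $\gamma\in\{1,2\}$, and all $\gamma$-admissible $(q,p)$ in dimension $k+d+1$ with $p\leq p_1$.
\end{proposition}

\begin{proof}
For $d=0$ this is Corollary \ref{low}. Let $d\geq1$, and assume the result in dimension $d-1$.

\emph{Step 1: local models.} To each $w\in\overline Y$ we attach a small ball $B$ about $w$ and a model $Y'$ that contains an isometric copy of $2B$.

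If $w\notin Y$, let $Y'=\Sigma Z$, where $Z$ is the link of $w$. We choose the gauge so that the magnetic potentials agree on $2B$.

If $w\in Y$, let $Y'$ be the torus of Lemma \ref{torus}, with no magnetic potential, and take $2B$ relatively compact in $Y$. The electric potential of $Y'$ is $0$ if $d=1$ and $V_0\one_{2B}$ if $d\geq2$. In the latter case we shrink $B$, and decrease $\ell$ if $d=2$, so that Proposition \ref{rough} applies.

Finitely many of these balls $B_i$ cover $\overline Y$. Denote their models by $Y_i$, with forms $Q_i$ and operators $L_i$. Choose $p_2>p_0$ so that $p_2$ satisfies \eqref{tip} with $n=d+1$, and so that the induction hypothesis holds up to $p_2$ for the finitely many links that occur. Fix $p_1\in(p_0,p_2)$ and let $p\leq p_1$.

\emph{Step 2: estimates for the models.} We claim that each $Y_i$ satisfies $(B_{p_2})$ and
\begin{equation}\label{model}
\Str\big(\tilde E_N(L_i),\sqrt{L_i}\big)\lesssim1 .
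\end{equation}
For a torus this follows from Lemma \ref{Bern}(i) and Propositions \ref{free} and \ref{rough}.

For $Y_i=\Sigma Z$ we have $\R^k\times C(Y_i)=\R^{k+1}\times C(Z)$, so the induction hypothesis gives \eqref{unit} for $Y_i$. By \eqref{StoB} and Lemma \ref{link}, $Y_i$ satisfies $(B_{p_2})$. In particular its spectrum is discrete. Then \eqref{unit} bounds $\Str(\tilde E_N(L_i),P_{Y_i})$. This gives \eqref{model}, because $P_{Y_i}-\sqrt{L_i}$ is bounded on $\tilde E_N(L_i)$.

Next, change the potentials of $Y_i$ on $2B_i$ so that they equal those of $Y$. By Lemma \ref{LP}(ii) for a suspension, and Lemma \ref{Bern}(i) for a torus, $(B_{p_2})$ persists. So $Y$ satisfies $(B_{p_2})$ by Lemma \ref{Bern}(ii), and $L_Y$ has discrete spectrum.

\emph{Step 3: gluing.} Let $\sum\chi_i=1$ be a Lipschitz partition of unity with $\chi_i$ supported in $B_i$. We check \eqref{defect} for $Y$, $Y_i$ and $\chi_i$, with $\varepsilon_N=O(1/N)$. Take a Lipschitz cutoff $\tilde\chi_i$, supported in $\frac32B_i$ and equal to $1$ near $\overline{B_i}$. Then
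\begin{align*}
Q_i(\chi_ig,g')-Q_Y(g,\chi_ig')={}&(Q_i-Q_Y)(\chi_ig,\tilde\chi_ig')\\
&+\big(Q_Y(\chi_ig,\tilde\chi_ig')-Q_Y(g,\chi_i\tilde\chi_ig')\big).
\end{align*}
At a singular point, $Q_i-Q_Y$ is bounded on $L^2(2B_i)$. At a regular point, the first term on the right is at most a constant times
\[
\|\chi_ig\|_{H^1}\|g'\|_2+\|g\|_2\|\tilde\chi_ig'\|_{H^1}.
\]
This uses $A\in L^\infty(2B_i)$ and, when $d=1$, the bounds $V_0\in L^1(2B_i)$ and $\|f\|_\infty^2\lesssim\|f\|_{H^1}\|f\|_2$. In both cases the two forms have equivalent norms on functions supported in $\frac32B_i$. Lemma \ref{forms}(i) now bounds both terms by $CN^{-1}\|g\|_{(N)}\|g'\|_{(N)}$.

Lemma \ref{cut} gives maps $T_{i,N}:E_N(L_Y)\to\tilde E_N(L_i)$ with
\[
\|T_{i,N}\|+\|\sqrt{L_i}\,T_{i,N}-T_{i,N}P_Y\|\lesssim1,\qquad\|g\|_p\leq\sum_i\|T_{i,N}g\|_p+o(1)\|g\|_p .
\]
We absorb the last term, and apply the resulting inequality to $g=U_{P_Y}b(t,x,r)$. Proposition \ref{transfer} and \eqref{model} yield
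\[
\Str(E_N(L_Y),P_Y)\lesssim1\qquad(N\geq N_0).
\]
Finally, apply \eqref{square} on $Y$, and Minkowski's inequality, using $q,p\geq2$. The low frequency part lies in a fixed finite-dimensional space, and Corollary \ref{low} applies to it because $\sigma<1+\nu_0(Y)$. This proves \eqref{unit}.
\end{proof}

\subsection{The proof of the Strichartz estimates}
Assume \eqref{cond}. By Proposition \ref{ind} with $k=0$, and scaling,
\[
\|e^{it\LL^{\gamma/2}}\varphi(\LL/N^2)f\|_{L^qL^p}\lesssim N^s\|\varphi(\LL/N^2)f\|_2,\qquad N\in2^\Z .
\]
By the same proposition and \eqref{StoB}, $X$ satisfies $(B_{p_1})$ for some $p_1>p$. The operator $\LL$ has trivial kernel, so \eqref{square} on $X$ gives \eqref{hom}.

For part (ii), compose \eqref{hom} for $(q,p)$ with the adjoint of \eqref{hom} for $(\tilde q,\tilde p)$. This bounds
\[
F\mapsto\int_\R\LL^{-1/2}e^{\pm i(t-\tau)\sqrt\LL}F(\tau)\,d\tau
\]
from $L^{\tilde q'}L^{\tilde p'}$ to $L^qL^p\cap L^\infty\dot H^s$. The case $q=\tilde q=2$ cannot occur, since $s_1(2,p)>\frac12$ for admissible $(2,p)$. Hence $q>\tilde q'$, and the Christ--Kiselev lemma \cite{CK} allows us to restrict the integral to $0<\tau<t$. Duhamel's formula gives \eqref{stri}.

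\subsection{The necessity of the condition \eqref{cond}}
The condition is automatic when $p=2$, and for links of dimension $0$. Suppose that \eqref{hom} holds with $p>2$. By \eqref{StoB}, $X$ satisfies $(B_p)$. By Lemma \ref{link}, $Y$ satisfies $(B_p)$ and \eqref{tip} holds.

Let $Z$ be a link of $Y$ of positive dimension. After a bounded change of $V_0$, a ball in $Y$ is isomorphic to a cap in $\Sigma Z$. This change preserves $(B_p)$, by Lemma \ref{LP}(ii). Lemma \ref{link} then shows that $Z$ satisfies $(B_p)$ and the inequality in \eqref{cond}. Repeating the argument reaches every iterated link. This completes the proof of Theorem \ref{main} and Corollary \ref{closed}.

\section{Applications: polyhedra and many-body potentials}

\subsection{Polyhedral domains}
The Dirichlet Laplacian is the Friedrichs operator of $\Omega$. For the Neumann condition, let $\tilde\Omega$ be the flat manifold made of two copies of $\Omega$, glued along the boundary points near which $\Omega$ is a half-space. The other boundary points lie in finitely many affine subspaces of codimension two. By truncation and logarithmic cutoffs, functions vanishing near them are dense in $H^1(\Omega)$. So the Neumann Laplacian is the restriction of the Friedrichs operator of $\tilde\Omega$ to even functions.

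\begin{proof}[Proof of Theorem \ref{poly}]
(i) We show by induction on $n$ that the components of the cross section of a polyhedral cone, or of its double, are stratified. Near a unit vector $w$ in its boundary, the cone coincides with $\R w\times\Omega'$, where $\Omega'\subset w^\perp$ is a finite disjoint union of polyhedral cones. So a small spherical ball about $w$ meets the cone in finitely many caps, taken over the components of the cross section of $\Omega'$. These components are the links.

For the double, either $\Omega'$ is a half-space and $w$ is a regular point, or the same description holds with $\tilde\Omega'$. Finitely many such caps and interior balls cover the cross section, so its completion is compact. As $V_0=0$, we have $1+\nu_0(Z)\geq(1+\dim Z)/2$ for every $Z$ in \eqref{cond}. Thus Theorem \ref{main} applies to all $p<\infty$.

(ii) We localize as in \cite{BGT,BFHM}. Let $M$ be $\Omega$ or $\tilde\Omega$. It is covered by finitely many balls, of radii at least some $\epsilon>0$, whose doubles are isomorphic to balls in $\R^n$ or in cones covered by the proof of (i). By \eqref{StoB} and Lemma \ref{Bern}(ii), $M$ satisfies $(B_p)$ for all $p<\infty$.

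Let $F_t(\lambda)=e^{it|\lambda|^\gamma}\varphi(\lambda^2/N^2)$, where $|t|\leq c_1N^{1-\gamma}$ and $c_1$ is small. By non-stationary phase, $F_t=F_t^0+F_t^1$. Here $F_t^0$ is even with Fourier support in $[-\epsilon/2,\epsilon/2]$, and $|F_t^1(\lambda)|\lesssim N^{-K}(1+|\lambda|)^{-K}$ for every $K$. By $(B_p)$, the term $F_t^1$ is negligible both on $M$ and on the cones. So \eqref{local} and part (i) give
\[
\|F_t(\sqrt\Delta)f\|_{L^q(|t|\leq c_1N^{1-\gamma};L^p(M))}\lesssim N^s\|f\|_2 .
\]
Summing over $O(N^{\gamma-1})$ time intervals costs a factor $N^{(\gamma-1)/q}$. We conclude with \eqref{square}, using $(B_p)$ for the low frequencies.
\end{proof}

\subsection{Many-body potentials}

\begin{proof}[Proof of Theorem \ref{many}]
Let $w$ be a unit vector in $\bigcup\Xi_j$. The terms with $w\notin\Xi_j$ are bounded near $w$. If $w\in\Xi_j$ and $z\in w^\perp$, then
\[
\dist(w\cos\theta+z\sin\theta,\Xi_j)=\sin\theta\,\dist(z,\Xi_j\cap w^\perp).
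\]
So the links over $w$ are the cross sections of the components for the arrangement $\{\Xi_j\cap w^\perp:w\in\Xi_j\}$ in $w^\perp$, with the same coefficients $a_j$. As in the proof of Theorem \ref{poly}(i), induction shows that each cross section is stratified. Hence Theorem \ref{main} applies.

If $2/q+n/p=n/2$, then $n\vt=2/q\leq1$. So \eqref{cond} holds for every iterated link, since $1+\dim Z<n$. It holds for $Y$ itself unless $q=2$ and $\nu_0(Y)=0$. If all $a_j\geq0$, then $1+\nu_0(Z)\geq(1+\dim Z)/2$ for every $Z$, and \eqref{cond} holds for all $p<\infty$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFHM} M. D. Blair, G. A. Ford, S. Herr and J. L. Marzuola, Strichartz estimates for the Schr\"odinger equation on polygonal domains, J. Geom. Anal. 22 (2012).
\bibitem{BFM} M. D. Blair, G. A. Ford and J. L. Marzuola, Strichartz estimates for the wave equation on flat cones, Int. Math. Res. Not. (2013), 562--591.
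\bibitem{BHSS} M. D. Blair, X. Huang, Y. Sire and C. D. Sogge, Uniform Sobolev estimates on compact manifolds involving singular potentials, Rev. Mat. Iberoam. 38 (2022).
\bibitem{Bl} S. Blunck, A H\"ormander-type spectral multiplier theorem for operators without heat kernel, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 2 (2003), 449--459.
\bibitem{BGT} N. Burq, P. G\'erard and N. Tzvetkov, Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds, Amer. J. Math. 126 (2004).
\bibitem{BPST1} N. Burq, F. Planchon, J. G. Stalker and A. S. Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential, J. Funct. Anal. 203 (2003).
\bibitem{BPST2} N. Burq, F. Planchon, J. G. Stalker and A. S. Tahvildar-Zadeh, Strichartz estimates for the wave and Schr\"odinger equations with potentials of critical decay, Indiana Univ. Math. J. 53 (2004).
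\bibitem{CT} J. Cheeger and M. Taylor, On the diffraction of waves by conical singularities I, II, Comm. Pure Appl. Math. 35 (1982).
\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001).
\bibitem{CS} T. Coulhon and A. Sikora, Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem, Proc. London Math. Soc. 96 (2008).
\bibitem{DGZ} P. D'Ancona, X. Gao and J. Zhang, $L^p$ bounds for wave operators with critical electromagnetic potentials, arXiv:2609.07464.
\bibitem{DPR} P. D'Ancona, V. Pierfelice and F. Ricci, On the wave equation associated to the Hermite and the twisted Laplacian, J. Fourier Anal. Appl. 16 (2010).
\bibitem{DKS} D. Dos Santos Ferreira, C. E. Kenig and M. Salo, On $L^p$ resolvent estimates for Laplace--Beltrami operators on compact manifolds, Forum Math. 26 (2014).
\bibitem{FSWZZ} L. Fanelli, X. Su, Y. Wang, J. Zhang and J. Zheng, Intertwining operators beyond the Stark effect, arXiv:2412.04406.
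\bibitem{FZZ} L. Fanelli, J. Zhang and J. Zheng, Dispersive estimates for 2D-wave equations with critical potentials, Adv. Math. 400 (2022).
\bibitem{Ford} G. A. Ford, The fundamental solution and Strichartz estimates for the Schr\"odinger equation on flat Euclidean cones, Comm. Math. Phys. 299 (2010).
\bibitem{Hong} Y. Hong, Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions, Discrete Contin. Dyn. Syst. 37 (2017).
\bibitem{IK} A. D. Ionescu and C. E. Kenig, Well-posedness and local smoothing of solutions of Schr\"odinger equations, Math. Res. Lett. 12 (2005).
\bibitem{Iv} O. Ivanovici, Counterexamples to Strichartz estimates for the wave equation in domains, Math. Ann. 347 (2010).
\bibitem{JZ1} Q. Jia and J. Zhang, Pointwise dispersive estimates for Schr\"odinger and wave equations in a conical singular space, arXiv:2411.16029.
\bibitem{JZ2} Q. Jia and J. Zhang, Strichartz estimates for the Schr\"odinger equation in high dimensional critical electromagnetic fields, arXiv:2412.02296.
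\bibitem{JZ3} Q. Jia and J. Zhang, Decay and Strichartz estimates for critical electromagnetic wave equations on conic manifolds, arXiv:2506.09635.
\bibitem{JZ4} Q. Jia and J. Zhang, The effect of geometric focusing on dispersive estimates for Schr\"odinger and wave equations, arXiv:2606.09280.
\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998), 955--980.
\bibitem{KU} P. C. Kunstmann and M. Uhl, Spectral multiplier theorems of H\"ormander type on Hardy and Lebesgue spaces, J. Operator Theory 73 (2015).
\bibitem{Miz} H. Mizutani, Remarks on endpoint Strichartz estimates for Schr\"odinger equations with the critical inverse-square potential, J. Differential Equations 263 (2017).
\bibitem{PST} F. Planchon, J. G. Stalker and A. S. Tahvildar-Zadeh, $L^p$ estimates for the wave equation with the inverse-square potential, Discrete Contin. Dyn. Syst. 9 (2003).
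\bibitem{So1} C. D. Sogge, Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds, J. Funct. Anal. 77 (1988).
\bibitem{So2} C. D. Sogge, Hangzhou Lectures on Eigenfunctions of the Laplacian, Princeton University Press, 2014.
\bibitem{Taira} K. Taira, Dispersive estimates and optimality for Schr\"odinger equations on product cones, arXiv:2503.21527.
\bibitem{WXZZ} J. Wang, C. Xu, F. Zhang and J. Zhang, $L^p$-estimates for the wave equation with partial inverse-square potentials, arXiv:2603.27111.
\bibitem{Wat} G. N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed., Cambridge University Press, 1944.
\bibitem{ZZ1} J. Zhang and J. Zheng, Global-in-time Strichartz estimates and cubic Schr\"odinger equation in a conical singular space, arXiv:1702.05813.
\bibitem{ZZ2} J. Zhang and J. Zheng, Strichartz estimates and wave equation in a conic singular space, Math. Ann. 376 (2020); arXiv:1804.02390.
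\end{thebibliography}

\end{document}
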